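\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=3em,label=\rm{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\ce}{\coloneqq}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title[The slope criterion for the Gross--Pitaevskii equation]{The slope criterion for traveling waves of the three-dimensional Gross--Pitaevskii equation}
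\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the orbital stability of ground state traveling waves of the
Gross--Pitaevskii equation in $\R^3$. Jones, Putterman, and Roberts predicted
that stability is decided by the sign of the derivative of the momentum with
respect to the speed. This criterion has been proved under a nondegeneracy
hypothesis, without which even the derivative was not known to be well defined
along a branch. We show that, outside a discrete set of subsonic speeds, every
ground state lies on a real analytic curve of ground states, and all ground
states of speed $c$ have the same momentum $p(c)$. The set of ground states is
stable if $p'(c)<0$, and every ground state is unstable if $p'(c)>0$. Neither
uniqueness nor nondegeneracy is assumed. The curves are obtained from a
finite-dimensional reduction and analytic cell decomposition. Their derivatives
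yield unstable directions, and the Pohozaev characterization of ground states
takes the place of coercivity. As an application, we find an interval of speeds
on which the ground states form stable sets although they do not minimize the
energy at fixed momentum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
We consider the Gross--Pitaevskii equation
\begin{equation}\label{GP}
 i\pt_tu+\Delta u+(1-|u|^2)u=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
a basic model for superfluids and Bose--Einstein condensates. Its energy is
\[
 E(u)\ce\frac12\|\nabla u\|_{L^2}^2+\frac14\bigl\||u|^2-1\bigr\|_{L^2}^2 .
\]
We normalize the phase at infinity and work in the energy space
\[
 \cE\ce\{u\in1+\dot H^1:|u|^2-1\in L^2\},\qquad
 \dot H^1\ce\{f\in L^6(\R^3):\nabla f\in L^2(\R^3)\},
\]
with the metric
\[
 \dist(u,\tilde u)\ce\|\nabla(u-\tilde u)\|_{L^2}
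 +\bigl\||u|^2-|\tilde u|^2\bigr\|_{L^2}.
\]
The momentum in the $x_1$-direction is
\begin{equation}\label{mom}
 P(u)\ce\frac12\int_{\R^3}\bigl(|u|^2-1-(\Re u-1)^2\bigr)\,\pt_1\Im u\,dx .
\end{equation}
This is the continuous extension to $\cE$ of
$\frac12\Im\int(\bar u-1)\pt_1u\,dx$; see Section~\ref{sec:chart}.
For each $u_0\in\cE$, equation \eqref{GP} has a unique solution
$u\in C(\R;\cE)$ with $u(0)=u_0$, and both $E$ and $P$ are conserved; see
\cite{Ge06} and \cite[Section~6]{CM17}.

A traveling wave $U(x_1-ct,x_2,x_3)$ solves \eqref{GP} when
\begin{equation}\label{TW}
 -\Delta U+ic\,\pt_1U+(|U|^2-1)U=0,\qquad x\in\R^3,
\end{equation}
that is, when $U$ is a critical point of the action $S_c\ce E-cP$.
A \emph{ground state} is a nonconstant solution $U\in\cE$ of \eqref{TW} whose
action is minimal among all such solutions. We write $\cG_c$ for the set of
ground states and $d(c)$ for their action. After the constructions in
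\cite{BOS04,BGS09}, Mari\c{s} \cite{M13} proved that $\cG_c\neq\varnothing$ for
every speed $0<c<\sqrt2$, where $\sqrt2$ is the speed of sound.

Jones and Roberts \cite{JR82} computed a branch of solutions of \eqref{TW}
numerically. As $c$ increases from $0$ to $\sqrt2$, the momentum first
decreases from $+\infty$ and then increases to $+\infty$. These two parts are
called the \emph{lower} and the \emph{upper} branch. The former begins with
large vortex rings, and the latter ends with rarefaction pulses.

\subsection{Stability and instability}
We use the following notion of orbital stability.

\begin{definition*}
A translation invariant set $\mathcal M\subset\cE$ is \emph{stable} if for each
$\eps>0$ there is $\delta>0$ such that all solutions of \eqref{GP} satisfy
\[
 \dist(u(0),\mathcal M)<\delta\quad\Longrightarrow\quad
 \sup_{t\in\R}\dist(u(t),\mathcal M)<\eps .
\]
A traveling wave is \emph{unstable} if the set of its translates is not stable.
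\end{definition*}

Adding phase rotations to the orbit does not change the notion of instability;
see Remark~\ref{rem:phase}.

Jones, Putterman, and Roberts \cite{JPR86} conjectured that the lower branch is
stable and the upper branch is unstable; see also \cite{BR04}. In terms of the
slope, the conjecture reads
\begin{equation}\label{JPR}
 \frac{dP(U_c)}{dc}<0\ \Longrightarrow\ \text{stability},\qquad
 \frac{dP(U_c)}{dc}>0\ \Longrightarrow\ \text{instability}.
\end{equation}
This has the form of the criterion of Grillakis, Shatah, and Strauss
\cite{GSS87}, but their theory does not apply, for two reasons. First, the
essential spectrum of the linearized operator
\begin{equation}\label{L}
 Lh\ce S_c''(U)h=-\Delta h+ic\,\pt_1h+(|U|^2-1)h+2\Re(\bar Uh)U
\end{equation}
on $L^2$ is $[0,\infty)$, so $L$ has no spectral gap. Second, traveling waves
are not radial, and ODE methods give no information on their uniqueness or on
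$\ker L$. The implicit function theorem therefore does not provide the branch
$c\mapsto U_c$ that appears in \eqref{JPR}. The existence of a continuum of
solutions on the upper branch and their instability are both raised as open
questions in \cite{M13}.

Two approaches to \eqref{JPR} have been developed. Chiron and Mari\c{s}
\cite{CM17} proved the stability of the set of minimizers of the energy at
fixed momentum whenever the minimum lies below the line $E=\sqrt2P$. This
method cannot reach the part of the lower branch above that line, nor the upper
branch. Lin, Wang, and Zeng \cite{LWZ16} proved both implications in
\eqref{JPR} for ground states, assuming that $\ker L$ is generated by the
translations, or a cylindrically symmetric version of this condition. Invariant
manifolds near unstable waves were then constructed in \cite{JLZ18}. It remains
open whether the nondegeneracy hypothesis holds throughout the subsonic range.
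Without it, Chiron and Mari\c{s} \cite{CM14} showed that $d$ is decreasing and
left continuous, and that $d'(c)=-P(U)$ for $U\in\cG_c$ wherever the derivative
exists. They also proved that ground states converge, after rescaling, to
ground states of the KP-I equation as $c\uparrow\sqrt2$.

\subsection{Main result}
Our aim is to prove \eqref{JPR} with no hypothesis on the kernel of $L$. The
first part of the theorem gives a meaning to the slope. Analyticity of curves
in $\cE$ refers to the global chart of Section~\ref{sec:chart}.

\begin{theorem}\label{thm:main}
There is a set $\Sigma\subset(0,\sqrt2)$, with no accumulation point in
$(0,\sqrt2)$, such that the following holds on each connected component $J$ of
$(0,\sqrt2)\setminus\Sigma$. Every ground state with speed in $J$ belongs to a
real analytic curve $J\ni c\mapsto U_c\in\cG_c$. The function $d$ is real
analytic on $J$, and
\[
 P(U)=p(c)\ce-d'(c)\qquad\text{for all $c\in J$ and $U\in\cG_c$}.
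\]
The derivative $p'$ either vanishes identically on $J$ or has no zero in $J$.
For $c\in J$, we have the following criteria.
\begin{enumerate}
\item If $p'(c)<0$, then $\cG_c$ is stable.
\item If $p'(c)>0$, then every $U\in\cG_c$ is unstable.
\end{enumerate}
\end{theorem}

\begin{remark*}
As in \cite{CM17}, the stability in (i) is that of a set. It gives the
stability of a single wave whenever that wave is isolated in $\cG_c$ modulo
translations. In (ii), we show that solutions leave a neighborhood of the orbit
of $U$. We do not construct a growing mode of the linearized equation, as is
done in \cite{LWZ16} under nondegeneracy. We also do not prove that $p'$ changes
sign only once, and we do not exclude intervals on which $p$ is constant.
\end{remark*}

We now describe the proof. Its starting point is the work of Fukaya and Hayashi
\cite{FH25,FH26} on algebraically decaying stationary solutions of double-power
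nonlinear Schr\"odinger equations, where the essential spectrum also reaches
zero. They solve the inhomogeneous linearized equation for the frequency
derivative of the profile, in a class larger than $L^2$. They then cut off this
solution to obtain an unstable direction, and run a Lyapunov argument in which
the Nehari characterization of ground states is used instead of coercivity.
Lyapunov arguments of this kind go back to \cite{SS85,GR91,O95}. We follow this
scheme, with the Pohozaev characterization of \cite{M13} in place of the Nehari
characterization. The relevant inhomogeneous equation is
\begin{equation}\label{eta}
 L\eta=P'(U),\qquad P'(U)=-i\pt_1U,
\end{equation}
and we solve it in the real Hilbert space
\[
 X\ce\{h_1+ih_2:h_1\in H^1(\R^3;\R),\ h_2\in\dot H^1(\R^3;\R)\}.
\]

In \cite{FH26}, the solution of the inhomogeneous equation comes from a shooting
analysis of the radial ODE, which also yields uniqueness and nondegeneracy.
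This step has no counterpart for \eqref{TW}, and we replace it by a different
argument. In a suitable chart the action is a polynomial with a Fredholm
Hessian. Together with compactness, this shows that the ground states with
speeds in a compact interval are described, up to translations, by finitely
many subanalytic sets of finite dimension. We decompose these sets into analytic
cells, taking the speed as the first coordinate. A cell lies either over a
single speed or over an interval. In the second case, each of its points lies
on an analytic curve parametrized by the speed, whatever the dimension of
$\ker L$. The derivative of that curve solves \eqref{eta}. The use of real
analyticity to deal with degenerate solutions goes back to Dancer \cite{D73};
see also \cite{BT03}. Here it is applied to the set of all minimizers, rather
than to the continuation of a nondegenerate solution.

Once $d$ is known to be smooth, part~(i) follows by adapting the convexity
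argument of Shatah \cite{S83}.

\subsection{Further results}
The instability criterion can be stated at every speed, including the speeds in
$\Sigma$, in terms of \eqref{eta} alone.

\begin{theorem}\label{thm:pair}
Let $0<c<\sqrt2$ and $U\in\cG_c$.
\begin{enumerate}
\item If \eqref{eta} has no solution in $X$, then $U$ is unstable.
\item If $\eta\in X$ solves \eqref{eta}, then $\pair{P'(U)}{\eta}$ does not
depend on the choice of $\eta$, and it equals $p'(c)$ when $c\notin\Sigma$.
If $\pair{P'(U)}{\eta}>0$, then $U$ is unstable.
\end{enumerate}
\end{theorem}

The next two theorems show that both cases of Theorem~\ref{thm:main} occur
beyond the range of \cite{CM17}. We recall from \cite[Theorem~1.1]{CM17} that
the infimum of $E$ under the constraint $P=q>0$ is at most $\sqrt2\,q$.

\begin{theorem}\label{thm:meta}
There exist $0<c_0<c_1<\sqrt2$ such that, for every $c\in(c_0,c_1)$, the set
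$\cG_c$ is stable and
\[
 E(U)>\sqrt2\,P(U)\qquad\text{for all }U\in\cG_c .
\]
In particular, these waves do not minimize the energy at fixed momentum.
\end{theorem}

Thus stability persists across the line $E=\sqrt2P$, as the numerical diagram
predicts. For the opposite sign of the slope, we give an explicit sufficient
condition based on a scaling. It plays the role of the $L^2$-scaling criterion
of \cite[Theorem~1.3]{FH26}, and it is suggested by the scaling argument of
\cite{dBS96} for KP-type equations.

\begin{theorem}\label{thm:scale}
Let $0<c<\sqrt2$, and assume that $U\in\cG_c$ satisfies
\begin{equation}\label{small}
 \bigl\||U|^2-1\bigr\|_{L^\infty}\le\frac1{26},\qquad
 4\bigl\|\nabla_\perp|U|\bigr\|_{L^2}\le\bigl\|\pt_1|U|\bigr\|_{L^2}.
\end{equation}
Then $U$ is unstable, and $p'(c)>0$ if $c\notin\Sigma$. Moreover, there is
$c_*<\sqrt2$ such that \eqref{small} holds for all $c\in(c_*,\sqrt2)$ and all
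$U\in\cG_c$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:gs} introduces the chart and collects the properties of ground
states and of $L$. Section~\ref{sec:curve} constructs the analytic curves and
the solution of \eqref{eta}. Section~\ref{sec:dir} determines when an unstable
direction exists and localizes it. Section~\ref{sec:inst} proves
Theorem~\ref{thm:pair} and Theorem~\ref{thm:main}\,(ii).
Section~\ref{sec:stab} proves Theorem~\ref{thm:main}\,(i) and
Theorem~\ref{thm:meta}, and Section~\ref{sec:scale} proves
Theorem~\ref{thm:scale}. Appendix~\ref{app} contains the proof of a compactness
result.

\subsection*{Notation}
We write $x=(x_1,x_\perp)$, $\nabla_\perp=(\pt_2,\pt_3)$,
$\Delta_\perp=\pt_2^2+\pt_3^2$, $\jx=(1+|x|^2)^{1/2}$, and
$\tau_yu=u(\cdot+y)$. All spaces are regarded as real vector spaces. We set
$(f,g)\ce\Re\int f\bar g\,dx$ and use $\pair{\cdot}{\cdot}$ for the
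corresponding duality pairings. For $h\in X$, the functions $h_1$ and $h_2$ are
its real and imaginary parts. The space $C_c^\infty$ of complex-valued test
functions is dense in $X$.

\section{Ground states}\label{sec:gs}

This section contains the elliptic facts needed later. We first describe the
energy space by a chart, then recall the variational characterization of ground
states, and finally study the linearized operator.

\subsection{The energy space}\label{sec:chart}
Fix a real-valued $\chi\in C_c^\infty$ with $\int\chi\,dx=1$, and define
\[
 \Phi(w)\ce1+w-\tfrac12\,\chi*w_2^2,\qquad w\in X .
\]
A chart of this type was introduced in \cite{Ge08} and used in \cite{LWZ16}.

\begin{lemma}\label{lem:chart}
The map $\Phi\colon X\to\cE$ is a homeomorphism commuting with translations.
The maps sending $w\in X$ to $\nabla u$, $|u|^2-1$, and $(\Re u-1)^2$, where
$u=\Phi(w)$, are continuous polynomials with values in $L^2$. On sets of
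bounded energy, $\|\Re u-1\|_{L^3}$ and $P(u)$ are bounded.
\end{lemma}

\begin{proof}
For $f,g\in\dot H^1$, we have
$\|fg\|_{L^3}+\|\nabla(fg)\|_{L^{3/2}}\lesssim\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}$.
Young's inequality and the bound
$\|\varphi-\chi*\varphi\|_{L^{3/2}}\lesssim\|\nabla\varphi\|_{L^{3/2}}$ then give
\[
 \|\chi*(fg)\|_{\dot H^1\cap L^3}+\|fg-\chi*(fg)\|_{L^2}
 \lesssim\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}.
\]
Write $u=\Phi(w)=1+v_1+iv_2$. Then $v_2=w_2$ and
$v_1=w_1-\frac12\chi*w_2^2\in\dot H^1\cap L^3\subset L^4$, and
\begin{equation}\label{mod}
 |u|^2-1=2w_1+(w_2^2-\chi*w_2^2)+v_1^2 .
\end{equation}
This proves the assertion on polynomials and the continuity of $\Phi$.
Conversely, if $u=1+v_1+iv_2\in\cE$, then
\[
 v_1=\tfrac12\bigl(|u|^2-1-|u-1|^2\bigr)\in(L^2+L^3)\cap L^6\subset L^3 .
\]
Put $w_2=v_2$ and $w_1=v_1+\frac12\chi*v_2^2\in\dot H^1$. Then \eqref{mod}
holds and shows that $w_1\in L^2$. All the embeddings used are continuous, so
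$\Phi^{-1}$ is continuous and the last assertion follows.
\end{proof}

In particular, $E\circ\Phi$ and $P\circ\Phi$ are continuous polynomials on $X$,
and $1+C_c^\infty$ is dense in $\cE$. If $u\in\cE$ and $h\in H^1$, then
$u+h\in\cE$ and
\begin{equation}\label{Pexp}
 P(u+h)=P(u)+(-i\pt_1u,h)+\tfrac12(-i\pt_1h,h).
\end{equation}
For $h\in C_c^\infty$, this follows by integration by parts from
$P(u)=\int(v_1+\frac12v_2^2)\pt_1v_2\,dx$, and the general case follows by
continuity. Thus $h\mapsto S_c(u+h)$ is a continuous polynomial on $H^1$, whose
derivative $S_c'(u)$ at $h=0$ is the left-hand side of \eqref{TW}.

\subsection{Variational characterization}
Define
\[
 A(u)\ce\tfrac12\|\nabla_\perp u\|_{L^2}^2,\qquad D\ce E-A,\qquad B_c\ce D-cP,
\]
so that $S_c=A+B_c$. For $u^\sigma(x)\ce u(x_1,\sigma x_\perp)$, we have
\[
 A(u^\sigma)=A(u),\qquad D(u^\sigma)=\sigma^{-2}D(u),\qquad
 P(u^\sigma)=\sigma^{-2}P(u).
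\]
If $u\in\cE\setminus\{1\}$, then $A(u)>0$, and hence there is
$\zeta\in C_c^\infty$ with
\begin{equation}\label{zeta}
 \pair{A'(u)}{\zeta}=(\nabla_\perp u,\nabla_\perp\zeta)=1 .
\end{equation}

\begin{proposition}[{\cite[Proposition~4.1]{M08}, \cite[Sections~6 and~7]{M13}}]
\label{prop:M}
Let $0<c<\sqrt2$. Every solution $U\in\cE$ of \eqref{TW} satisfies $B_c(U)=0$,
and
\begin{equation}\label{min}
 d(c)=\min\{A(u):u\in\cE\setminus\{1\},\ B_c(u)=0\}>0 .
\end{equation}
The minimizers are the functions $U^\sigma$ with $U\in\cG_c$ and $\sigma>0$.
After a translation, each ground state is symmetric under rotations about the
$x_1$-axis.
\end{proposition}

In particular, $cP(U)=D(U)>0$ for $U\in\cG_c$. We shall use \eqref{min} in the
following form.

\begin{lemma}\label{lem:var}
If $u\in\cE$ and $B_c(u)<0$, then $A(u)>d(c)$. Consequently, $d$ is strictly
decreasing, and
\begin{equation}\label{barrier}
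 u\in\cE,\quad A(u)=d(c)\quad\Longrightarrow\quad S_c(u)\ge d(c).
\end{equation}
\end{lemma}

\begin{proof}
For $u_\lambda(x)=u(\lambda x_1,x_\perp)$, we have
\[
 B_c(u_\lambda)=\frac\lambda2\|\pt_1u\|_{L^2}^2
 +\frac1{4\lambda}\bigl\||u|^2-1\bigr\|_{L^2}^2-cP(u).
\]
Since $u\ne1$, this tends to $+\infty$ as $\lambda\to\infty$, and so it vanishes
for some $\lambda>1$. Then $d(c)\le A(u_\lambda)=A(u)/\lambda<A(u)$. This gives
\eqref{barrier}. If $U\in\cG_c$ and $c<c'<\sqrt2$, then $B_{c'}(U)<0$, and hence
$d(c')<A(U)=d(c)$.
\end{proof}

The next result is a variant of the compactness theorem in
\cite[Section~6]{M13}. We prove it in Appendix~\ref{app}.

\begin{proposition}\label{prop:cpt}
Let $0<c<\sqrt2$, and let $(u_n)\subset\cE$ satisfy
\[
 \limsup_{n\to\infty}A(u_n)\le d(c),\qquad B_c(u_n)\to0,\qquad P(u_n)\to q>0 .
\]
Then, after translations, a subsequence converges in $\cE$ to a minimizer of
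\eqref{min}.
\end{proposition}

\begin{lemma}\label{lem:d}
Let $0<c<\sqrt2$.
\begin{enumerate}
\item For $U\in\cG_c$, we have $d(c')\le d(c)-P(U)(c'-c)+O(|c'-c|^2)$ as
$c'\to c$.
\item If $c_n\to c$ and $U_n\in\cG_{c_n}$, then, after translations, a
subsequence of $(U_n)$ converges in $\cE$ to an element of $\cG_c$. In
particular, $d$ is continuous.
\end{enumerate}
Moreover, $d(c)\to\infty$ as $c\downarrow0$.
\end{lemma}

\begin{proof}
(i) Take $\zeta$ as in \eqref{zeta} for $u=U$. Since $S_c'(U)=0$, we have
$\pair{B_c'(U)}{\zeta}=-1$. By the implicit function theorem,
$B_{c'}(U+s\zeta)=0$ for some $s=-P(U)(c'-c)+O(|c'-c|^2)$. Hence
$d(c')\le A(U+s\zeta)=d(c)+s+O(s^2)$.

(ii) Put $u_n=U_n^{\sigma_n}$ with $\sigma_n^2=P(U_n)$. Then $P(u_n)=1$,
$B_c(u_n)=c_n-c$, and $A(u_n)=d(c_n)$. By (i) and Proposition~\ref{prop:cpt}, we
may assume that $u_n\to u=U^\sigma$ with $U\in\cG_c$ and $\sigma>0$. These
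functions satisfy
\[
 \sigma_n^{-2}A'(u_n)+B_{c_n}'(u_n)=0,\qquad \sigma^{-2}A'(u)+B_c'(u)=0 .
\]
Testing against $\zeta$ from \eqref{zeta}, we obtain $\sigma_n\to\sigma$.
Therefore $U_n\to U$ in $\cE$.

Finally, for $U\in\cG_c$, choose $\sigma$ with $D(U^\sigma)=1$. Then
$E(U^\sigma)=1+d(c)$ and $P(U^\sigma)=1/c$. Since $P$ is bounded on sets of
bounded energy, the last assertion follows.
\end{proof}

\subsection{The linearized operator}
Fix $0<c<\sqrt2$ and $U\in\cG_c$. By \cite{Gr04} (see also
\cite[Proposition~2.1]{BGS09}), $U$ is smooth and
\begin{equation}\label{decay}
 |U-1|\lesssim\jx^{-2},\qquad
 \bigl||U|^2-1\bigr|+|\nabla^kU|\lesssim\jx^{-3}\quad(k\ge1).
\end{equation}
The references give the case $k=1$. The higher derivatives are handled by
interior elliptic estimates for the equations $L\pt_jU=0$. In particular,
$\nabla U\in L^{6/5}\subset X^*$. The quadratic form of $L$ is
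\begin{equation}\label{form}
 \pair{Lh}{h}=\int_{\R^3}\Bigl(|\nabla h|^2-2c\,h_1\pt_1h_2
 +(|U|^2-1)|h|^2+2\bigl(\Re(\bar Uh)\bigr)^2\Bigr)dx .
\end{equation}

\begin{lemma}\label{lem:L}
The operator $L\colon X\to X^*$ is bounded, symmetric, and Fredholm of index
zero. Moreover, for $h\in X$,
\begin{equation}\label{index}
 \pair{A'(U)}{h}=0\quad\Longrightarrow\quad\pair{Lh}{h}\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
If $U$ is replaced by $1$, the right-hand side of \eqref{form} is bounded on $X$
and is at least
\[
 \Bigl(1-\frac c{\sqrt2}\Bigr)\bigl(\|\nabla h\|_{L^2}^2+2\|h_1\|_{L^2}^2\bigr).
\]
Multiplication by a function in $L^3$ is compact from $\dot H^1$ to $L^2$, and
both $U-1$ and $||U|^2-1|^{1/2}$ belong to $L^3$ by \eqref{decay}. Hence $L$ is
a compact perturbation of an isomorphism.

To prove \eqref{index}, take $\zeta$ as in \eqref{zeta} for $u=U$. By density,
we may assume that $h\in C_c^\infty$. The implicit function theorem gives
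$\beta(s)=O(s^2)$ with $A(U+sh+\beta(s)\zeta)=d(c)$. By \eqref{barrier},
\[
 d(c)\le S_c(U+sh+\beta(s)\zeta)=d(c)+\frac{s^2}2\pair{Lh}{h}+O(|s|^3),
\]
which proves the claim.
\end{proof}

\section{Construction of analytic curves of ground states}\label{sec:curve}

In this section, we prove the first part of Theorem~\ref{thm:main} and solve
\eqref{eta} for $c\notin\Sigma$. We reduce the problem to finitely many analytic
equations in finite dimensions, and then apply cell decomposition.

\subsection{Reduction to finite dimensions}
By Lemma~\ref{lem:chart},
\[
 F(c,w)\ce S_c(\Phi(w))
\]
is a continuous polynomial on $\R\times X$. For $w\in X$, set
$T_wk\ce k-\chi*(w_2k_2)$.

\begin{lemma}\label{lem:F}
We have $\pt_wF(c,w)=0$ if and only if $\Phi(w)$ solves \eqref{TW}. If
$U=\Phi(w)\in\cG_c$, then $T_w$ is an automorphism of $X$, and
\begin{equation}\label{hess}
 \pt_w^2F(c,w)=T_w^*LT_w,\qquad \pt_w(P\circ\Phi)(w)=T_w^*P'(U).
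\end{equation}
\end{lemma}

\begin{proof}
The map $T_w$ is a bijection of $C_c^\infty$, with inverse
$k\mapsto k+\chi*(w_2k_2)$. For $k\in C_c^\infty$,
\[
 \Phi(w+sk)=\Phi(w)+sT_wk-\frac{s^2}2\,\chi*k_2^2 .
\]
Thus $\pt_wF(c,w)k=\pair{S_c'(\Phi(w))}{T_wk}$, and the first assertion follows
by density. If $\Phi(w)\in\cG_c$, then $w_2\in L^3$ by \eqref{decay}. Hence
$k\mapsto\chi*(w_2k_2)$ is bounded from $X$ to $H^1$, and $T_w$ is an
automorphism. The above expansion gives \eqref{hess} on $C_c^\infty$, and
therefore on $X$.
\end{proof}

\begin{lemma}\label{lem:red}
Let $I\subset(0,\sqrt2)$ be a compact interval. There are finitely many closed
boxes $Q_i\subset\R\times\R^{n_i}$ and maps $W_i$ with values in
$X\setminus\{0\}$, real analytic near $Q_i$, with the following properties. Put
\[
 f_i(c,z)\ce F(c,W_i(c,z)),\qquad
 Z_i\ce\{(c,z)\in Q_i:c\in I,\ \nabla_zf_i(c,z)=0\}.
\]
\begin{enumerate}
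\item If $(c,z)\in Z_i$, then $\Phi(W_i(c,z))$ is a nonconstant solution of
\eqref{TW}.
\item Each ground state of speed $c\in I$ is a translate of $\Phi(W_i(c,z))$ for
some $i$ and some $(c,z)\in Z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K\ce\{(c,w)\in I\times X:\Phi(w)\in\cG_c\}$, and fix
$(\bar c,\bar w)\in\mathcal K$. By Lemmas~\ref{lem:L} and~\ref{lem:F}, the
Hessian $\pt_w^2F(\bar c,\bar w)$ is symmetric and Fredholm. Its kernel $N$ has
finite dimension, and it induces an isomorphism from $Y\ce N^\perp$ onto $Y^*$.
By the analytic implicit function theorem \cite{BT03}, the solutions of
$\pt_wF(c,w)|_Y=0$ near $(\bar c,\bar w)$ are exactly the points
\[
 w=W(c,z)=\bar w+z+g(c,z),\qquad z\in N,
\]
where $g$ is analytic near $(\bar c,0)$, takes values in $Y$, and vanishes at
$(\bar c,0)$. Since $\pt_zg$ takes values in $Y$, such a point is a critical
point of $F(c,\cdot)$ if and only if $\nabla_z[F(c,W(c,z))]=0$. Choose a closed
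box $Q$ centered at $(\bar c,0)$ so small that $W$ is analytic near $Q$ and
$W\ne0$ on $Q$. There is an open neighborhood $O$ of $(\bar c,\bar w)$ in which
every critical point has the form $(c,W(c,z))$ with $(c,z)\in Q$.

Since $\mathcal K$ is a separable metric space, countably many such
neighborhoods $O_1,O_2,\dots$ cover it. Suppose that for every $n$ there is
$(c_n,w_n)\in\mathcal K$ none of whose translates lies in
$O_1\cup\dots\cup O_n$. By Lemmas~\ref{lem:d}\,(ii) and~\ref{lem:chart},
suitable translates converge along a subsequence to a point of $\mathcal K$.
This point lies in some $O_i$, a contradiction. Hence finitely many of the
$O_i$ suffice.
\end{proof}

\subsection{Cell decomposition}
We call a subset of $\R^n$ \emph{definable} if it is globally subanalytic, and
we call a function definable if its graph is. The \emph{analytic cells} in $\R$
are the points and the open intervals. An analytic cell in $\R^{n+1}$ is either
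the graph of a definable analytic function on an analytic cell in $\R^n$, or the
region strictly between two ordered graphs of this kind over the same cell,
with $\pm\infty$ allowed as boundary functions.

\begin{proposition}[{\cite[Section~8]{DM94}, \cite[Section~4]{DM96}}]
\label{prop:cell}
The definable sets are closed under finite unions, complements, products, and
coordinate projections. They include the semialgebraic sets and the graph of
the restriction to a closed box of any function that is real analytic near that
box. Every definable set is a finite disjoint union of analytic cells.
\end{proposition}

It follows that a set described by a first-order formula in definable data is
again definable. We need the following consequence.

\begin{lemma}\label{lem:sect}
Let $G\subset\R\times\R^n$ be bounded and definable. There is a finite set
$\Sigma_G\subset\R$ with the following property. If $(\bar c,\bar z)\in G$ and
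$\bar c$ lies in a component $J$ of $\R\setminus\Sigma_G$, then there is an
analytic map $z\colon J\to\R^n$ such that $z(\bar c)=\bar z$ and $(c,z(c))\in G$
for all $c\in J$.
\end{lemma}

\begin{proof}
Decompose $G$ into analytic cells. The projection of each cell to the first
axis is a point or an open interval, and we let $\Sigma_G$ consist of these
points and of the endpoints of these intervals. The projection of the cell
containing $(\bar c,\bar z)$ then contains $J$. We define the coordinates of
$z(c)$ one at a time, following the inductive description of this cell. If the
next coordinate is given by the graph of a function, we use that function. If
it ranges between functions $\alpha<\beta$, which are finite because $G$ is
bounded, we use $(1-t)\alpha+t\beta$, with the constant $t\in(0,1)$ determined
by $(\bar c,\bar z)$.
\end{proof}

We can now construct the curves.

\begin{theorem}\label{thm:curve}
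There is a set $\Sigma$ for which all assertions of Theorem~\ref{thm:main}
preceding \textup{(i)} and \textup{(ii)} hold. Moreover, for $c\notin\Sigma$ and
$U\in\cG_c$, equation \eqref{eta} has a solution $\eta\in X$ with
\begin{equation}\label{slope}
 \pair{P'(U)}{\eta}=p'(c).
\end{equation}
\end{theorem}

\begin{proof}
Let $I\subset(0,\sqrt2)$ be a compact interval. By Lemma~\ref{lem:red} and the
definition of ground states,
\[
 d(c)=\min\bigcup_i\{f_i(c,z):(c,z)\in Z_i\},\qquad c\in I .
\]
Hence $d|_I$ is definable, and so are the sets
\[
 G_i\ce\{(c,z)\in Z_i:f_i(c,z)=d(c)\}.
\]
Every point of $G_i$ gives a ground state, and every ground state with speed in
$I$ is obtained in this way up to a translation. The sets on which $d''$ exists
and is positive, negative, or zero are also definable, so they are finite
unions of points and intervals. Let $\Sigma_I$ be the finite subset of $I$
consisting of the boundary points of these three sets, the endpoints of $I$,
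and the points of the sets $\Sigma_{G_i}\cap I$. Write $(0,\sqrt2)$ as a locally
finite union of compact intervals $I_k$ with disjoint interiors, and put
$\Sigma\ce\bigcup_k\Sigma_{I_k}$. This set has no accumulation point in
$(0,\sqrt2)$.

Let $J$ be a component of $(0,\sqrt2)\setminus\Sigma$, and let $U$ be a ground
state with speed in $J$. We apply Lemma~\ref{lem:sect} to a set $G_i$ that
represents a translate of $U$, and then translate back. This gives an analytic
curve $J\ni c\mapsto w_c\in X$ such that $U_c\ce\Phi(w_c)\in\cG_c$ and $U_c$
passes through $U$. Thus $d(c)=F(c,w_c)$ is analytic on $J$. Since
$\pt_wF(c,w_c)=0$, we have
\[
 d'(c)=\pt_cF(c,w_c)=-P(U_c).
\]
As $U$ was arbitrary, all ground states of speed $c\in J$ have momentum
$p(c)=-d'(c)$. The sign of $p'=-d''$ is constant on $J$ by the choice of
$\Sigma$.

Finally, differentiating $\pt_wF(c,w_c)=0$ in $c$ gives
\[
 \pt_w^2F(c,w_c)\,\pt_cw_c=\pt_w(P\circ\Phi)(w_c).
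\]
By \eqref{hess}, the function $\eta\ce T_{w_c}\pt_cw_c$ solves \eqref{eta}.
Differentiating $p(c)=P(\Phi(w_c))$ gives \eqref{slope}.
\end{proof}

\section{Construction of an unstable direction}\label{sec:dir}

Throughout this section, $0<c<\sqrt2$ is arbitrary, and $U\in\cG_c$ is symmetric
about the $x_1$-axis. We call $\psi\in X$ an \emph{unstable direction} if
\begin{equation}\label{dir}
 \pair{P'(U)}{\psi}=0,\qquad\pair{L\psi}{\psi}<0 .
\end{equation}
If $\eta$ solves \eqref{eta}, then $\pair{P'(U)}{k}=\pair{Lk}{\eta}=0$ for all
$k\in\ker L$. Hence $\gamma\ce\pair{P'(U)}{\eta}$ does not depend on the choice
of $\eta$.

\begin{theorem}\label{thm:dir}
If \eqref{eta} has no solution in $X$, then an unstable direction exists. If
\eqref{eta} has a solution, then an unstable direction exists if and only if
$\gamma>0$.
\end{theorem}

\begin{proof}
We first find a negative direction of $L$. By \eqref{decay},
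$\Lambda\ce x_\perp\cdot\nabla_\perp U$ belongs to $H^1$. Applying
$x_\perp\cdot\nabla_\perp$ to \eqref{TW} gives
$L\Lambda=-2\Delta_\perp U=2A'(U)$, and an integration by parts gives
$\pair{A'(U)}{\Lambda}=0$. With $\zeta$ as in \eqref{zeta} for $u=U$, the
function $\vartheta\ce\Lambda-s\zeta$ therefore satisfies
\[
 \pair{L\vartheta}{\vartheta}=-4s+O(s^2)<0
\]
for small $s>0$. We fix such an $s$ and put $b\ce\pair{P'(U)}{\vartheta}$.

If \eqref{eta} has no solution, the Fredholm alternative gives $k\in\ker L$ with
$\pair{P'(U)}{k}=1$. Then $\psi=\vartheta-bk$ satisfies \eqref{dir}. If $\eta$
is a solution and $\gamma>0$, then $\psi=\vartheta-(b/\gamma)\eta$ satisfies
\[
 \pair{P'(U)}{\psi}=0,\qquad
 \pair{L\psi}{\psi}=\pair{L\vartheta}{\vartheta}-\frac{b^2}\gamma<0 .
\]

Conversely, let $\eta$ solve \eqref{eta}, and let $\psi$ satisfy \eqref{dir}.
By \eqref{index}, we have $\pair{A'(U)}{\psi}\ne0$. Put
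$X_\psi\ce\{h\in X:\pair{Lh}{\psi}=0\}$. For $h\in X_\psi$, choose $t$ with
$\pair{A'(U)}{h+t\psi}=0$. Then \eqref{index} gives
\[
 \pair{Lh}{h}\ge-t^2\pair{L\psi}{\psi}\ge0 .
\]
Since $\eta\in X_\psi$, we obtain $\gamma=\pair{L\eta}{\eta}\ge0$. If
$\gamma=0$, the Cauchy--Schwarz inequality shows that $L\eta$ vanishes on
$X_\psi$. It also vanishes on $\psi$, and $X=X_\psi\oplus\R\psi$. Thus
$\pt_1U=0$, which is impossible.
\end{proof}

We next localize the unstable direction. The functions $\pt_1U,\pt_2U,\pt_3U$
are linearly independent, because $U-1$ is a nonzero element of $L^6$. Hence we
may fix $\zeta_1,\zeta_2,\zeta_3\in C_c^\infty$ with
\begin{equation}\label{dual}
 (\pt_kU,i\zeta_j)=\delta_{jk}.
\end{equation}

\begin{lemma}\label{lem:loc}
If an unstable direction exists, then there is $\psi\in C_c^\infty$ such that
\begin{equation}\label{dirloc}
 (\pt_jU,i\psi)=0\quad(j=1,2,3),\qquad\pair{L\psi}{\psi}<0,\qquad
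 \pair{A'(U)}{\psi}\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Write the given unstable direction as $\psi_e+\psi_o$, where $\psi_e$ is its
average over the group generated by the reflections in $x_2$ and $x_3$. By the
symmetry of $U$,
\[
 \pair{L\psi_e}{\psi_o}=\pair{A'(U)}{\psi_o}=\pair{P'(U)}{\psi_o}=0 .
\]
Since $\pair{L\psi_o}{\psi_o}\ge0$ by \eqref{index}, the function $\psi_e$ also
satisfies \eqref{dir}. Now $(\pt_1U,i\psi_e)=\pair{P'(U)}{\psi_e}=0$, and
$(\pt_jU,i\psi_e)=0$ for $j=2,3$ by parity. Take $\varphi_n\in C_c^\infty$ with
$\varphi_n\to\psi_e$ in $X$. Since $\nabla U\in X^*$, the functions
\[
 \varphi_n-\sum_{j=1}^3(\pt_jU,i\varphi_n)\zeta_j
\]
also converge to $\psi_e$. They satisfy the first two conditions in
\eqref{dirloc} for large $n$, and the third then follows from \eqref{index}.
\end{proof}

\section{Proof of instability}\label{sec:inst}

The following proposition is the analogue for \eqref{GP} of
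\cite[Proposition~6.1]{FH26}. The inequality \eqref{barrier} involves only the
constraint $A$, so the argument needs closeness to $U$ only in $\dot H^1$.

\begin{proposition}\label{prop:inst}
Let $U\in\cG_c$, and let $\psi\in C_c^\infty$ satisfy \eqref{dirloc}. There are
$\eps,C>0$ such that, for all small $s>0$, the solution of \eqref{GP} with
$u(0)=U+s\psi$ leaves the set
\[
 \cV_\eps\ce\Bigl\{u\in\cE:
 \inf_{y\in\R^3}\|\nabla(\tau_yu-U)\|_{L^2}<\eps\Bigr\}
\]
at some time $0<t\le C/s$. In particular, $U$ is unstable.
\end{proposition}

\begin{proof}
\textbf{Step 1:} Modulation.
By \eqref{dual}, the Jacobian in $y$ of the system
\begin{equation}\label{orth}
 (\tau_yu-U,i\zeta_j)=0,\qquad j=1,2,3,
\end{equation}
is the identity at $(y,u)=(0,U)$. For $u$ close to $U$ in $1+\dot H^1$, the
implicit function theorem gives a unique small solution $y$, and
$|y|\lesssim\|\nabla(u-U)\|_{L^2}$. The quantity $\|\nabla(\tau_yU-U)\|_{L^2}$
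is $O(|y|)$, and it is bounded away from zero outside each neighborhood of
$y=0$. For small $\eps$, the solution therefore extends by translation to a
continuous map $y\colon\cV_\eps\to\R^3$. The function
$\tilde u\ce\tau_{y(u)}u$ satisfies
\begin{equation}\label{close}
 (\tilde u-U,i\zeta_j)=0,\qquad\|\nabla(\tilde u-U)\|_{L^2}\lesssim\eps .
\end{equation}
By \eqref{dual}, \eqref{dirloc}, and \eqref{close}, there are unique numbers
$b_j(\tilde u)=O(\eps)$ such that
\begin{equation}\label{a}
 a\ce\psi-\sum_{j=1}^3b_j(\tilde u)\zeta_j
 \quad\text{satisfies}\quad(\pt_k\tilde u,ia)=0,\quad k=1,2,3 .
\end{equation}
Define
\[
 \mathcal A(u)\ce(\tilde u-U,i\psi),\qquad
 \mathcal P(u)\ce\pair{S_c'(\tilde u)}{a}.
\]
Both functionals are continuous on $\cV_\eps$, and $\mathcal A$ is bounded there
by \eqref{close} and the Sobolev inequality.

\medskip
\noindent\textbf{Step 2:} The derivative of $\mathcal A$.
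Let $u(t)$ be a solution of \eqref{GP} that stays in $\cV_\eps$ on a time
interval. The left-hand side of \eqref{orth}, with $u=u(t)$, is of class $C^1$
in $(t,y)$. Hence $y(t)\ce y(u(t))$ is of class $C^1$. Since $\pt_tu=-iE'(u)$,
every fixed $h\in C_c^\infty$ satisfies
\[
 \frac d{dt}(\tilde u-U,ih)
 =\sum_{k=1}^3y_k'(t)(\pt_k\tilde u,ih)-\pair{E'(\tilde u)}{h}.
\]
The left-hand side vanishes for $h=\zeta_j$. We subtract these three identities,
multiplied by $b_j(\tilde u)$, from the identity for $h=\psi$. By \eqref{a}, the
terms containing $y'$ cancel, and
$\pair{P'(\tilde u)}{a}=(\pt_1\tilde u,ia)=0$. Thus
\begin{equation}\label{Adot}
 \frac d{dt}\mathcal A(u(t))=-\pair{E'(\tilde u)}{a}=-\mathcal P(u(t)).
\end{equation}

\medskip
\noindent\textbf{Step 3:} A lower bound for $|\mathcal P|$.
Write $\pair{L\psi}{\psi}=-4\kappa$ with $\kappa>0$. The second derivative of
$\lambda\mapsto S_c(\tilde u+\lambda a)$ is given by \eqref{form}, with $h=a$
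and with $U$ replaced by $\tilde u+\lambda a$. The function $a$ is supported in
a fixed compact set, and $a-\psi=O(\eps)$ in $C^1$. Therefore, if $\lambda_0$
and $\eps$ are small, this derivative is at most $-2\kappa$ for
$|\lambda|\le\lambda_0$. Taylor's formula gives
\begin{equation}\label{taylor}
 S_c(\tilde u+\lambda a)\le S_c(u)+\lambda\mathcal P(u)-\kappa\lambda^2,
 \qquad u\in\cV_\eps,\quad|\lambda|\le\lambda_0 .
\end{equation}
Since $\pair{A'(U)}{\psi}\ne0$, we may decrease $\lambda_0$ so that the two
numbers $A(U\pm\lambda_0\psi)-d(c)$ have opposite signs. After decreasing
$\eps$, the same is true of $A(\tilde u\pm\lambda_0a)-d(c)$. Hence
$A(\tilde u+\lambda a)=d(c)$ for some $|\lambda|<\lambda_0$, and \eqref{barrier}
and \eqref{taylor} yield
\begin{equation}\label{gap}
 d(c)\le S_c(u)+\frac{\mathcal P(u)^2}{4\kappa},\qquad u\in\cV_\eps .
\end{equation}

\medskip
\noindent\textbf{Step 4:} Conclusion.
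For $u=U$, we have $a=\psi$ and $\mathcal P(U)=0$. Thus \eqref{taylor} gives
$S_c(U+s\psi)\le d(c)-\kappa s^2$ for $0<s\le\lambda_0$. By conservation of
$S_c$ and \eqref{gap}, the solution with this initial value satisfies
$|\mathcal P(u(t))|\ge2\kappa s$ as long as it stays in $\cV_\eps$. In
particular, $\mathcal P(u(t))$ does not change sign during that time. By
\eqref{Adot}, the exit time is at most
$\sup_{\cV_\eps}|\mathcal A|/(\kappa s)$. Since $U+s\psi\to U$ in $\cE$ as
$s\downarrow0$, the wave $U$ is unstable.
\end{proof}

\begin{remark}\label{rem:phase}
Suppose that $u_n\in\cE$ and $\dist(u_n,e^{i\theta_n}U)\to0$, and let $\theta$
be a limit point of $(\theta_n)$ modulo $2\pi$. Along a subsequence,
$u_n-1\to e^{i\theta}(U-1)$ in $L^6$, so $|1+e^{i\theta}(U-1)|=|U|$. This means
that $\Re[(e^{i\theta}-1)(U-1)]=0$. If $e^{i\theta}\ne1$, then $U-1$ takes
values in a real line, and $P(U)=0$ by \eqref{Pexp}, a contradiction. Hence
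$\dist(u_n,U)\to0$. It follows that the solutions in
Proposition~\ref{prop:inst} also leave a fixed $\dist$-neighborhood of
$\{e^{i\theta}\tau_yU:\theta\in\R,\ y\in\R^3\}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:pair} and of
Theorem~\ref{thm:main}\,\textup{(ii)}]
After a translation, $U$ is symmetric about the $x_1$-axis. The independence of
the choice of $\eta$ was shown at the beginning of Section~\ref{sec:dir}, and
the identity $\pair{P'(U)}{\eta}=p'(c)$ for $c\notin\Sigma$ is \eqref{slope}.
Under either instability hypothesis of Theorem~\ref{thm:pair},
Theorem~\ref{thm:dir} and Lemma~\ref{lem:loc} provide $\psi\in C_c^\infty$
satisfying \eqref{dirloc}, and Proposition~\ref{prop:inst} applies. Finally,
Theorem~\ref{thm:main}\,(ii) follows from Theorem~\ref{thm:pair}\,(ii) and
Theorem~\ref{thm:curve}.
\end{proof}

\section{Proof of stability}\label{sec:stab}

In this section, we complete the proof of Theorem~\ref{thm:main} and then prove
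Theorem~\ref{thm:meta}.

\subsection{Convexity of the least action}
The inequality \eqref{barrier}, used at two neighboring speeds, confines
$A(u(t))$ to a short interval.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(i)}]
Let $c\notin\Sigma$ and $d''(c)=-p'(c)>0$. If $\cG_c$ is not stable, there are
solutions $u_n$, times $t_n$, and $\eps>0$ such that
\[
 \dist(u_n(0),\cG_c)\to0,\qquad\dist(u_n(t_n),\cG_c)\ge\eps .
\]
By Lemma~\ref{lem:d}\,(ii), we may assume that $u_n(0)\to U\in\cG_c$. For every
small $\delta>0$, strict convexity gives
\[
 S_{c\pm\delta}(U)=d(c)\pm\delta d'(c)<d(c\pm\delta).
\]
For large $n$, the conservation laws then imply
$S_{c\pm\delta}(u_n(t))<d(c\pm\delta)$ for all $t\in\R$. By \eqref{barrier}, the
continuous function $A(u_n(t))$ never takes the values $d(c\pm\delta)$. Since
$A(u_n(0))\to d(c)$ and $d$ is strictly decreasing, we conclude that
\[
 d(c+\delta)<A(u_n(t))<d(c-\delta),\qquad t\in\R,
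\]
for large $n$. As $\delta$ is arbitrary, $A(u_n(t_n))\to d(c)$. Moreover,
\[
 B_c(u_n(t_n))=S_c(u_n(0))-A(u_n(t_n))\to0,\qquad P(u_n(t_n))\to p(c)>0 .
\]
By Propositions~\ref{prop:cpt} and~\ref{prop:M}, translates of $u_n(t_n)$
converge along a subsequence to $V^\sigma$ with $V\in\cG_c$ and $\sigma>0$. All
ground states of speed $c$ have momentum $p(c)$, so
$p(c)=P(V^\sigma)=\sigma^{-2}p(c)$. Thus $\sigma=1$, which contradicts the choice
of $t_n$.
\end{proof}

\subsection{Stable waves that do not minimize the energy}
We use the following description of the transonic limit, here and in
Section~\ref{sec:scale}.

\begin{proposition}[{\cite[Theorem~6]{CM14}}]\label{prop:KP}
Let $c_n\uparrow\sqrt2$, $U_n\in\cG_{c_n}$, and $\eps_n=(2-c_n^2)^{1/2}$. Then
$d(c_n)/\eps_n$ converges to a positive constant. Moreover, define $a_n$ by
\[
 |U_n(x)|=1+\eps_n^2a_n(\eps_nx_1,\eps_n^2x_\perp).
\]
After translations, a subsequence of $(a_n)$ converges in $W^{1,r}(\R^3)$, for
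every $1<r<\infty$, to a ground state $\mathcal W\ne0$ of the KP-I equation.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:meta}]
By Lemma~\ref{lem:d} and Proposition~\ref{prop:KP}, the function
$d(c)/(\sqrt2-c)$ is continuous on $(0,\sqrt2)$ and tends to $+\infty$ at both
endpoints. Let $q_0$ be its minimum, and let $c_0$ be the largest point at which
the minimum is attained. Then
\[
 m(c)\ce d(c)-q_0(\sqrt2-c)
\]
is nonnegative, vanishes at $c_0$, and is positive on $(c_0,\sqrt2)$. For
$U\in\cG_{c_0}$, Lemma~\ref{lem:d}\,(i) gives
\[
 0\le m(c)\le\bigl(q_0-P(U)\bigr)(c-c_0)+O(|c-c_0|^2)
\]
on both sides of $c_0$. Hence $P(U)=q_0$ and $m(c)=O(|c-c_0|^2)$.

Choose $c_1\in(c_0,\sqrt2)$ with $(c_0,c_1)\cap\Sigma=\varnothing$. On
$(c_0,c_1)$, the sign of $m''=-p'$ is constant. If $m''\le0$ there, then
$m(c)/(c-c_0)$ is positive and nonincreasing, which contradicts
$m(c)=O(|c-c_0|^2)$. Thus $p'<0$ on $(c_0,c_1)$, and $\cG_c$ is stable for these
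speeds by Theorem~\ref{thm:main}\,(i). Convexity also gives $m'>0$ on this
interval. For $c\in(c_0,c_1)$ and $U\in\cG_c$, we conclude that
\[
 E(U)-\sqrt2P(U)=d(c)+(\sqrt2-c)d'(c)=m(c)+(\sqrt2-c)m'(c)>0 .\qedhere
\]
\end{proof}

\section{A scaling criterion}\label{sec:scale}

In this section, we obtain an unstable direction from a scaling that preserves
the momentum. Theorem~\ref{thm:dir} then determines the sign of the slope.

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Assume \eqref{small}. Since $U$ does not vanish, we can write
$U=\rho e^{i\theta}$ with $\rho=\sqrt{1+\mu}$, where $\mu$ and $\theta$ are
smooth and tend to zero at infinity. For functions of this form,
\begin{equation}\label{madelung}
 E=\int_{\R^3}\Bigl(\frac{|\nabla\mu|^2}{8(1+\mu)}
 +\frac{1+\mu}2|\nabla\theta|^2+\frac{\mu^2}4\Bigr)dx,\qquad
 P=\frac12\int_{\R^3}\mu\,\pt_1\theta\,dx ;
\end{equation}
see \cite[Section~1]{CM14} for the second formula. For small $|s|$, define
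$U_s\ce\sqrt{1+\mu_s}\,e^{i\theta_s}$, where
\[
 \mu_s(x)\ce e^{5s/2}\mu(e^sx_1,e^{2s}x_\perp),\qquad
 \theta_s(x)\ce e^{3s/2}\theta(e^sx_1,e^{2s}x_\perp).
\]
By \eqref{decay}, we have $|\pt_sU_s|+|\nabla\pt_sU_s|\lesssim\jx^{-2}$
uniformly in $s$. Dominated convergence shows that $(U_s-U)/s$ converges in
$H^1$ to $\psi\ce\pt_sU_s|_{s=0}$. Since $P(U_s)=P(U)$, we have
$\pair{P'(U)}{\psi}=0$. Since $S_c'(U)=0$, the function $f(s)\ce S_c(U_s)$
satisfies
\[
 f(s)=f(0)+\frac{s^2}2\pair{L\psi}{\psi}+o(s^2).
\]

The integrals of $\mu_s^2$ and $(\pt_1\theta_s)^2$ do not depend on $s$. Hence
\eqref{madelung} gives, with a constant $C_0$,
\begin{align*}
 f(s)=C_0&+\int_{\R^3}
 \frac{e^{2s}(\pt_1\mu)^2+e^{4s}|\nabla_\perp\mu|^2}{8(1+e^{5s/2}\mu)}\,dx\\
 &+\frac12\int_{\R^3}\Bigl((e^{2s}+e^{9s/2}\mu)|\nabla_\perp\theta|^2
 +e^{5s/2}\mu(\pt_1\theta)^2\Bigr)dx .
\end{align*}
We use $f'(0)=0$ to write $\pair{L\psi}{\psi}=f''(0)-\frac52f'(0)$, which
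eliminates the last term. With $\nu\ce\mu/(1+\mu)$, a direct computation gives,
for every $\alpha\in\R$,
\[
 \Bigl(\pt_s^2-\frac52\pt_s\Bigr)\frac{e^{\alpha s}}{1+e^{5s/2}\mu}\bigg|_{s=0}
 =\frac{\alpha(\alpha-\frac52)-5\alpha\nu+\frac{25}2\nu^2}{1+\mu}.
\]
Therefore
\begin{align*}
 2\pair{L\psi}{\psi}=\int_{\R^3}\Bigl[
 &\Bigl(-1-10\nu+\frac{25}2\nu^2\Bigr)(\pt_1\rho)^2
 +\Bigl(6-20\nu+\frac{25}2\nu^2\Bigr)|\nabla_\perp\rho|^2\\
 &+(9\mu-1)|\nabla_\perp\theta|^2\Bigr]dx .
\end{align*}
By \eqref{small}, we have $|\mu|\le1/26$ and $|\nu|\le1/25$, so
\[
 2\pair{L\psi}{\psi}\le-\frac12\|\pt_1\rho\|_{L^2}^2
 +7\|\nabla_\perp\rho\|_{L^2}^2\le-\frac1{16}\|\pt_1\rho\|_{L^2}^2 .
\]
The right-hand side is negative, since otherwise $\mu=0$ and $P(U)=0$. Thus
$\psi$ is an unstable direction. By Lemma~\ref{lem:loc} and
Proposition~\ref{prop:inst}, the wave $U$ is unstable. If $c\notin\Sigma$, then
Theorem~\ref{thm:dir} and \eqref{slope} give $p'(c)>0$.

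Suppose finally that \eqref{small} fails for ground states $U_n\in\cG_{c_n}$
with $c_n\uparrow\sqrt2$. We pass to the subsequence in
Proposition~\ref{prop:KP}. Taking $r=4$, we see that $(a_n)$ is bounded in
$L^\infty$, so $\||U_n|^2-1\|_{L^\infty}=O(\eps_n^2)$. Taking $r=2$ and using
$\pt_1\mathcal W\ne0$, we obtain
\[
 \frac{\|\nabla_\perp|U_n|\|_{L^2}}{\|\pt_1|U_n|\|_{L^2}}
 =\eps_n\frac{\|\nabla_\perp a_n\|_{L^2}}{\|\pt_1a_n\|_{L^2}}\to0 .
\]
Hence \eqref{small} holds for large $n$, a contradiction.
\end{proof}

\appendix
\section{Compactness of minimizing sequences}\label{app}

We prove Proposition~\ref{prop:cpt} by concentration-compactness. The formula
\eqref{mom} makes the regularization procedure of \cite{M13} unnecessary for the
present nonlinearity. Indeed, \eqref{mom} and the Cauchy--Schwarz inequality
give
\[
 \sqrt2\,|P(u)|\le D(u)+\|\Re u-1\|_{L^4}^2D(u)^{1/2},
\]
and hence
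\begin{equation}\label{lower}
 B_c(u)\ge\Bigl(1-\frac c{\sqrt2}\Bigr)D(u)-\|\Re u-1\|_{L^4}^2D(u)^{1/2},
 \qquad u\in\cE .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:cpt}]
\textbf{Step 1:} A nonconstant weak limit.
We have $D(u_n)=B_c(u_n)+cP(u_n)\to cq>0$, so $E(u_n)$ is bounded. By
Lemma~\ref{lem:chart}, the sequence $f_n\ce\Re u_n-1$ is bounded in
$\dot H^1\cap L^3$. By \eqref{lower}, $\liminf\|f_n\|_{L^4}>0$. Summing the
Sobolev inequality over a partition of $\R^3$ into unit cubes $K$ gives
\[
 \|f_n\|_{L^4}^4\lesssim\sup_K\|f_n\|_{L^4(K)}
 \bigl(\|f_n\|_{L^3}^3+\|\nabla f_n\|_{L^2}^3\bigr).
\]
After translations and extraction of a subsequence, we therefore find
$u\in\cE\setminus\{1\}$ such that $u_n\to u$ in $L^4_{\mathrm{loc}}$ and
\begin{equation}\label{weak}
 \nabla u_n\rightharpoonup\nabla u,\qquad
 |u_n|^2-1\rightharpoonup|u|^2-1\qquad\text{in }L^2 .
\end{equation}
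In particular, $0<A(u)\le d(c)$.

\medskip
\noindent\textbf{Step 2:} Splitting.
Let $H$ be any of the functionals $A$, $D$, and $P$. For fixed
$h\in C_c^\infty$, the above convergences and \eqref{Pexp} give
\[
 H(u_n+h)-H(u_n)\to H(u+h)-H(u).
\]
Put $w=\Phi^{-1}(u)$, and choose $g_k\in C_c^\infty$ with $g_k\to w$ in $X$. Then
$h_k\ce\Phi(w-g_k)-\Phi(w)$ belongs to $C_c^\infty$, and $H(u+h_k)\to H(1)=0$.
If $k(n)\to\infty$ slowly enough, the functions $r_n\ce u_n+h_{k(n)}\in\cE$
satisfy
\begin{equation}\label{split}
 H(r_n)=H(u_n)-H(u)+o(1),\qquad H\in\{A,D,P\}.
\end{equation}

\medskip
\noindent\textbf{Step 3:} Strong convergence.
By \eqref{split}, we have $A(r_n)<d(c)$ for large $n$. Lemma~\ref{lem:var} gives
$B_c(r_n)\ge0$, and hence $B_c(u)\le0$. Since $A(u)\le d(c)$, the same lemma
excludes $B_c(u)<0$. Thus $B_c(u)=0$, and $A(u)=d(c)$ by \eqref{min}. It follows
from \eqref{split} that $A(r_n)\to0$ and $B_c(r_n)\to0$, while $E(r_n)$ is
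bounded. The anisotropic Sobolev inequality
\[
 \|f\|_{L^6}^3\lesssim\prod_{j=1}^3\|\pt_jf\|_{L^2}
\]
gives $r_n-1\to0$ in $L^6$. Since $\Re r_n-1$ is bounded in $L^3$, it tends to
zero in $L^4$, and \eqref{lower} yields $D(r_n)\to0$. Hence $E(u_n)\to E(u)$ by
\eqref{split}. The convergences in \eqref{weak} are therefore strong, and
$u_n\to u$ in $\cE$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR04}
N.~G. Berloff and P.~H. Roberts,
\emph{Motions in a Bose condensate: X. New results on the stability of
axisymmetric solitary waves of the Gross--Pitaevskii equation},
J. Phys. A \textbf{37} (2004), 11333--11351.

\bibitem{BGS09}
F.~B\'ethuel, P.~Gravejat, and J.-C. Saut,
\emph{Travelling waves for the Gross--Pitaevskii equation II},
Comm. Math. Phys. \textbf{285} (2009), 567--651.

\bibitem{BOS04}
F.~B\'ethuel, G.~Orlandi, and D.~Smets,
\emph{Vortex rings for the Gross--Pitaevskii equation},
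J. Eur. Math. Soc. \textbf{6} (2004), 17--94.

\bibitem{dBS96}
A.~de Bouard and J.-C. Saut,
\emph{Remarks on the stability of generalized KP solitary waves},
Contemp. Math. \textbf{200} (1996), 75--84.

\bibitem{BT03}
B.~Buffoni and J.~Toland,
\emph{Analytic theory of global bifurcation},
Princeton University Press, 2003.

\bibitem{CM14}
D.~Chiron and M.~Mari\c{s},
\emph{Rarefaction pulses for the nonlinear Schr\"odinger equation in the
transonic limit},
Comm. Math. Phys. \textbf{326} (2014), 329--392.

\bibitem{CM17}
D.~Chiron and M.~Mari\c{s},
\emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero
conditions at infinity},
Arch. Ration. Mech. Anal. \textbf{226} (2017), 143--242; arXiv:1203.1912.

\bibitem{D73}
E.~N. Dancer,
\emph{Global structure of the solutions of non-linear real analytic eigenvalue
problems},
Proc. London Math. Soc. (3) \textbf{27} (1973), 747--765.

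\bibitem{DM94}
L.~van den Dries and C.~Miller,
\emph{On the real exponential field with restricted analytic functions},
Israel J. Math. \textbf{85} (1994), 19--56.

\bibitem{DM96}
L.~van den Dries and C.~Miller,
\emph{Geometric categories and o-minimal structures},
Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem{FH25}
N.~Fukaya and M.~Hayashi,
\emph{Instability of stationary solutions for double power nonlinear
Schr\"odinger equations in one dimension},
arXiv:2304.14337.

\bibitem{FH26}
N.~Fukaya and M.~Hayashi,
\emph{Instability theory of stationary solutions for nonlinear Schr\"odinger
equations},
arXiv:2610.39830.

\bibitem{Ge06}
P.~G\'erard,
\emph{The Cauchy problem for the Gross--Pitaevskii equation},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006), 765--779.

\bibitem{Ge08}
P.~G\'erard,
\emph{The Gross--Pitaevskii equation in the energy space},
Contemp. Math. \textbf{473} (2008), 129--148.

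\bibitem{GR91}
J.~M. Gon\c{c}alves Ribeiro,
\emph{Instability of symmetric stationary states for some nonlinear
Schr\"odinger equations with an external magnetic field},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{54} (1991), 403--433.

\bibitem{Gr04}
P.~Gravejat,
\emph{Decay for travelling waves in the Gross--Pitaevskii equation},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 591--637.

\bibitem{GSS87}
M.~Grillakis, J.~Shatah, and W.~Strauss,
\emph{Stability theory of solitary waves in the presence of symmetry, I},
J. Funct. Anal. \textbf{74} (1987), 160--197.

\bibitem{JLZ18}
J.~Jin, Z.~Lin, and C.~Zeng,
\emph{Invariant manifolds of traveling waves of the 3D Gross--Pitaevskii
equation in the energy space},
Comm. Math. Phys. \textbf{364} (2018), 981--1039.

\bibitem{JPR86}
C.~A. Jones, S.~J. Putterman, and P.~H. Roberts,
\emph{Motions in a Bose condensate: V. Stability of solitary wave solutions of
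non-linear Schr\"odinger equations in two and three dimensions},
J. Phys. A \textbf{19} (1986), 2991--3011.

\bibitem{JR82}
C.~A. Jones and P.~H. Roberts,
\emph{Motions in a Bose condensate: IV. Axisymmetric solitary waves},
J. Phys. A \textbf{15} (1982), 2599--2619.

\bibitem{LWZ16}
Z.~Lin, Z.~Wang, and C.~Zeng,
\emph{Stability of traveling waves of nonlinear Schr\"odinger equation with
nonzero condition at infinity},
Arch. Ration. Mech. Anal. \textbf{222} (2016), 143--212.

\bibitem{M08}
M.~Mari\c{s},
\emph{Nonexistence of supersonic traveling waves for nonlinear Schr\"odinger
equations with nonzero conditions at infinity},
SIAM J. Math. Anal. \textbf{40} (2008), 1076--1103.

\bibitem{M13}
M.~Mari\c{s},
\emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero
conditions at infinity},
Ann. of Math. (2) \textbf{178} (2013), 107--182.

\bibitem{O95}
M.~Ohta,
\emph{Instability of standing waves for the generalized Davey--Stewartson
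system},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{62} (1995), 69--80.

\bibitem{S83}
J.~Shatah,
\emph{Stable standing waves of nonlinear Klein--Gordon equations},
Comm. Math. Phys. \textbf{91} (1983), 313--327.

\bibitem{SS85}
J.~Shatah and W.~Strauss,
\emph{Instability of nonlinear bound states},
Comm. Math. Phys. \textbf{100} (1985), 173--190.

\end{thebibliography}

\end{document}
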